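\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{On the deformation of classes in $K_2$ of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every class in $K_2\otimes\Q$ of an elliptic curve over $\Qb$ deforms algebraically with the curve. Moreover, any finite number of classes, on distinct members of the Legendre family, are fibers of a single class over a connected base. As a consequence, $L'(E,0)$ is given by an Eichler-type integral for every elliptic curve $E$ over $\Q$.
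\end{abstract}

\noindent{\it keywords}: elliptic curves, $K_2$, tame symbol, regulator, Eichler integral

\noindent{\it 2020 Mathematics Subject Classification}: 19F27, 14C25, 11G40

\section{Introduction}

For a smooth irreducible variety $X$ over a field $k$, let $K_2^T(X)$ be the subspace of $K_2(k(X))\otimes\Q$ on which all the tame symbols vanish. If $X$ is a complex projective curve, the regulator of $\xi=\sum n_i\{f_i,g_i\}\in K_2^T(X)$ on a homology class $\gamma$ is
\[ r(\xi,\gamma)=\frac1{2\pi}\int_\gamma\sum_i n_i\left(\log|f_i|\,\dd\arg g_i-\log|g_i|\,\dd\arg f_i\right).\]

Many of the known classes on elliptic curves come in families. This is true of the classes that Bloch \cite{Bl} built from torsion points, and of the symbols attached to tempered families of polynomials by Rodriguez-Villegas \cite{RV} and by Doran and Kerr \cite{DK}. Their regulators can be studied by differentiating with respect to the parameter, as was done by Collino \cite{Co}. Recently, Graham, Horawa, Lack, and Luo \cite{GHLL} wrote the regulators of Bloch's classes on the universal curve over $Y(N)$ as Eichler integrals of Eisenstein series of weight 3. They deduced formulas for $L(E,2)$ for curves with complex multiplication and for a few other curves, and found more formulas numerically. They point out the surprising fact that one series accounts for several unrelated curves.

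Other classes are constructed on one curve at a time. By the work of Beilinson \cite{Be,SS} and the modularity theorem \cite{BCDT}, every elliptic curve $E$ over $\Q$ carries a class $\xi\in K_2^T(E)$ with
\begin{equation}\label{eq:Be}
r(\xi,\gamma)=L'(E,0),
\end{equation}
where $\gamma$ generates $H_1(E(\C),\Z)^-$. The construction uses a modular parametrization, which is lost as soon as $E$ moves. Can such a class, or an arbitrary one, be deformed with the curve?

In genus $g\geq2$ the answer is negative: the regulator vanishes on a very general curve \cite{Co}, but not on all curves over $\Qb$ (see, for instance, \cite{LJ}). To our knowledge the question was open in genus 1. We answer it in a strong form. Fix $\Qb\subset\C$, let $S=\mathbb{P}^1\setminus\{0,1,\infty\}$ over $\Qb$, and let $\E\to S$ be the Legendre family
\[E_t:\quad y^2=x(x-1)(x-t).\]

\begin{thm}\label{thm:main}
Let $t_1,\dots,t_n\in S(\Qb)$ be distinct, and let $\xi_i\in K_2^T(E_{t_i})$ be arbitrary classes over $\Qb$. Then there are a connected curve $B$, \'etale over $S$, points $b_i\in B(\Qb)$ above $t_i$, and a class $\Xi\in K_2^T(\E\times_SB)$ whose restriction to the fiber over $b_i$ is $\xi_i$ for every $i$.
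\end{thm}

In particular, every class can be deformed to zero. Applied to the classes in (\ref{eq:Be}), the theorem gives the following.

\begin{thm}\label{thm:L}
Let $t_0,t_1,\dots,t_n\in S(\Qb)$ be distinct. For $1\leq i\leq n$, let $C_i$ be an elliptic curve over $\Q$, identified with $E_{t_i}$ over $\Qb$, and let $\gamma_i$ generate $H_1(C_i(\C),\Z)^-$. Then there are a path through $t_0,\dots,t_n$ and a function $a(t)$, algebraic over $\Q(t)$ and holomorphic along the path, such that
\[L'(C_i,0)=\frac1{2\pi}\,\mathrm{Im}\int_{t_0}^{t_i}a(t)\left(\int_{\gamma_i}\frac{\dd x}{y}\right)\dd t,\qquad 1\leq i\leq n.\]
Here $\gamma_i$ is transported to $E_t$ along the path.
\end{thm}

On the upper half plane these are Eichler integrals of one function, the product of a modular form of weight 3 and an algebraic function of $t$. We do not claim that this function is an Eisenstein series, so the identities found numerically in \cite{GHLL} do not follow.

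The proof of Theorem \ref{thm:main} turns the vanishing of tame symbols into a square system of equations in the zeros and poles of the functions. This system may be degenerate. We make it nondegenerate by adding symbols that vanish on the given fibers.

\section{Theta quotients}

For an abelian group $G$, we write $(\ell)$ for the element of the group ring $\Z[G]$ given by $\ell\in G$. We put $\Delta_\ell=(\ell)-(0)$, and we denote the augmentation ideal by $I$. Thus $I^2$ consists of the divisors of degree zero and sum zero.

Let $G=\Z^r$, with basis $e_1,\dots,e_r$, and write $\ell=\sum\ell_je_j$. The rule $D_j(\ell)=\ell_j\cdot(\ell)$ defines a derivation of $\Z[G]$, so $D_jI^m\subset I^{m-1}$. A homomorphism $P:G\to E_t(\C)$ is the same thing as a point of the fiber power $\E^r$ above $t$. We call $P$ {\it regular} for $\eps=\sum n_\ell(\ell)$ if $P(\ell)\neq0$ whenever $n_\ell\neq0$.

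Uniformize $E_t$ by means of $\dd x/y$, let $\sigma$ be the corresponding Weierstrass function, and lift $P$ to a homomorphism $q:G\to\C$. Set
\[F_\eps(z)=\prod_\ell\sigma(z+q(\ell))^{n_\ell}.\]
If $\eps\in I^2$, this is an elliptic function of $z$ with divisor $\sum n_\ell(-P(\ell))$. In that case
\begin{equation}\label{eq:shift}
F_{\Delta_a\eps}(z)=\frac{F_\eps(z+q(a))}{F_\eps(z)},
\end{equation}
and the right side is unchanged if $F_\eps$ is replaced by any function with the same divisor. Hence, for $\eps\in I^3$, the function $F_\eps$ is a rational function of $(z,P)\in\E^{r+1}$ defined over $\Q$. If also $n_0=0$, then
\[\phi_\eps(P)=F_\eps(0)\]
is a rational function on $\E^r$, which is finite and nonzero wherever $P$ is regular for $\eps$.

Now let $\delta=\sum n_\ell(\ell)\in I^4$, and let $P$ be regular for $\delta$. We define
\[T_j^\delta=\phi_{D_j\delta},\qquad T^\delta(P)=\sum_jT_j^\delta(P)\otimes e_j=\sum_\ell n_\ell\,\sigma(q(\ell))\otimes\ell\ \in\ \C^*\otimes G.\]
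The last expression shows that $T^\delta$ is additive in $\delta$ and independent of the basis.

For $\lambda\in G$ and $\eps\in I^3$ we have $D_j(\Delta_\lambda\eps)=\lambda_j\cdot(\lambda)\eps+\Delta_\lambda D_j\eps$. Therefore, if $P$ is regular for $\eps$ and for $(\lambda)\eps$,
\begin{equation}\label{eq:key}
T_j^{\Delta_\lambda\eps}(P)=F_\eps(q(\lambda))^{\lambda_j}\,\frac{F_{D_j\eps}(q(\lambda))}{F_{D_j\eps}(0)}.
\end{equation}

\begin{lem}\label{lem:switch}
Suppose that $P(\lambda)=P(\mu)=0$.
\begin{itemize}
\item[(a)] If $P$ is regular for $\eps\in I^3$, then $T^{\Delta_\lambda\eps}(P)=\phi_\eps(P)\otimes\lambda$.
\item[(b)] If $P$ is regular for $\eps\in I^2$, then $T^{\Delta_\lambda\Delta_\mu\eps}(P)=0$.
\end{itemize}
\end{lem}

\pf Part (a) follows from (\ref{eq:key}), because $q(\lambda)$ is a period and both $F_\eps$ and $F_{D_j\eps}$ are elliptic. Part (b) follows from (a), because $\phi_{\Delta_\mu\eps}(P)=1$ by (\ref{eq:shift}). \qed

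\section{The relationship with the tame symbol}

Let $E$ be an elliptic curve. For functions with divisors $(f)=\sum a_R(R)$ and $(g)=\sum b_{R'}(R')$, Bloch's diamond operation is
\[(f)\diamond(g)=\sum a_Rb_{R'}(R-R').\]
We regard it as an element of $I^4\subset\Z[E]$, without imposing any relation. By the {\it divisor} of an expression $Z=\sum\{f_i,g_i\}$ we mean $\sum(f_i)\diamond(g_i)$. Every element of $I^4=I^2\cdot I^2$ is the divisor of such an expression. We will use the following result of Goncharov and Levin.

\begin{thm}[{\cite[Section 3]{GL}}]\label{thm:GL}
Let $E$ be an elliptic curve over an algebraically closed field $k$. If the divisor of $Z$ is zero, then a nonzero multiple of $Z$ lies in the subgroup of $K_2(k(E))$ generated by the symbols $\{c,h\}$ with $c\in k^*$ and $h\in k(E)^*$.
\end{thm}

Over $\Qb$, it follows that two elements of $K_2^T(E)$ that have expressions with the same divisor are equal. Indeed, a multiple of their difference has the form $\sum\{c_\nu,h_\nu\}$, where we may take the $c_\nu$ multiplicatively independent. Since the tame symbols vanish, each $h_\nu$ is constant, and $K_2(\Qb)\otimes\Q=0$ by Garland's theorem \cite{Ga}.

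Suppose that $E=E_t$ and the functions in $Z$ are defined over a field $K\subset\C$, and that all their zeros and poles are $K$-rational. Let $\partial_R$ be the tame symbol at $R$, and put
\[\partial Z=\sum_R\partial_R(Z)\otimes R\ \in\ K^*\otimes E(K)\otimes\Q.\]
The next lemma is a version of a computation in \cite{GL}.

\begin{lem}\label{lem:tame}
Let $P:G\to E(K)$ be regular for $\delta\in I^4$, and suppose that the divisor of $Z$ is $P_*\delta$. Then
\[\partial Z=-\sum_jT_j^\delta(P)\otimes P(e_j).\]
If $\partial Z=0$, then $Z$ can be moved into $K_2^T(E)$ by adding a rational combination of symbols $\{c,h\}$ with $c\in K^*$ and $h\in K(E)^*$.
\end{lem}

\pf It suffices to check the formula over $\C$. Since $\partial\{c,h\}=0$ for constant $c$, Theorem \ref{thm:GL} allows us to use any expression with divisor $P_*\delta$. Write $\delta$ as a sum of terms $\sum a_\ell b_m(\ell-m)$, where $\sum a_\ell(\ell)$ and $\sum b_m(m)$ lie in $I^2$. For each term take
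\[f(z)=\prod_\ell\sigma(z-q(\ell))^{a_\ell},\qquad g(z)=\prod_m\sigma(z-q(m))^{b_m}.\]
Let a star denote the leading Laurent coefficient at a point. Signs can be ignored, and $\sigma^*(-z)=\pm\sigma^*(z)$. Thus
\begin{align*}
\partial\{f,g\}&=\sum_mb_m\,f^*(q(m))\otimes P(m)-\sum_\ell a_\ell\,g^*(q(\ell))\otimes P(\ell)\\
&=-\sum_{\ell,m}a_\ell b_m\,\sigma^*(q(\ell-m))\otimes P(\ell-m).
\end{align*}
Adding over all terms gives the formula, since $\sigma^*(q(\ell))=\sigma(q(\ell))$ on the support of $\delta$.

For the last assertion, tensor the exact sequence
\[0\to I^2\to\Z[E(K)]\to\Z\oplus E(K)\to0\]
with $K^*\otimes\Q$. By Weil reciprocity and the hypothesis, $\sum\partial_R(Z)\otimes(R)$ maps to zero. It is therefore a rational combination of elements $c\otimes(h)$, and $c\otimes(h)$ is the collection of tame symbols of $\{c,h\}$. \qed

\section{One divisor for all the classes}

From now on $t_i$ and $\xi_i$ are as in Theorem \ref{thm:main}.

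\begin{prop}\label{prop:div}
There are a group $G=\Z^r$, an element $\delta\in I^4$, an integer $M>0$, and homomorphisms $P_i:G\to E_{t_i}(\Qb)$, regular for $\delta$, such that for all $i$ and $j$:
\begin{itemize}
\item[(i)] $P_{i*}\delta$ is the divisor of an expression for $M\xi_i$;
\item[(ii)] $T_j^\delta(P_i)=1$;
\item[(iii)] $2P_i(e_j)\neq0$;
\item[(iv)] $e_j$ has coefficient $\pm1$ in $\delta$, and no other multiple of $e_j$ occurs in $\delta$.
\end{itemize}
\end{prop}

\pf We arrange the conditions in turn.

{\it Condition (i).} Write a common multiple of each $\xi_i$ as a sum of terms $\{f,g\}+\{g^{-1},f\}=2\{f,g\}$. The divisor $d_i$ of this expression changes sign under $R\mapsto-R$, so the origin does not occur in it. Choose a free abelian group $G_i$ of finite rank, a homomorphism $\rho_i:G_i\to E_{t_i}(\Qb)$, and $\delta_i\in I^4\subset\Z[G_i]$ with $\rho_{i*}\delta_i=d_i$. We may assume that $\rho_i(a)$ has infinite order for some $a\in G_i$.

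The part $\delta_i'$ of $\delta_i$ supported on $\ker\rho_i$ has degree zero. Replace $\delta_i$ by $\delta_i+\delta_i'\Delta_a^3$. This element is still in $I^4$ and has the same image, and now $\rho_i$ is regular for it. Put
\[G=\bigoplus_i(G_i\oplus\Z u_i),\qquad\delta=\sum_i(u_i)\delta_i.\]
Let $P_i$ equal $\rho_i$ on $G_i$ and vanish on $u_i$. For $h\neq i$, let $P_i$ vanish on $G_h$ and send $u_h$ to a nonzero point. Then $P_i$ is regular for $\delta$, and $P_{i*}\delta=d_i$.

{\it Condition (ii).} By Lemma \ref{lem:tame}, the image of $T^\delta(P_i)$ in $\Qb^*\otimes P_i(G)$ is torsion. After multiplying $\delta$ and $M$ by an integer, this image is zero for every $i$. Hence $T^\delta(P_i)$ is a sum of terms $c\otimes\lambda$ with $c\in\Qb^*$ and $P_i(\lambda)=0$.

For each $i$ and each such term, adjoin four free generators $b,a_1,a_2,a_3$ to $G$, and add to $\delta$ the element
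\[\Delta_\lambda\eps,\qquad\text{where }\eps=(b)\Delta_{a_1}\Delta_{a_2}\Delta_{a_3}.\]
Choose the points $P_i(a_k)$ so that their eight subset sums are distinct. As a function of $P_i(b)$, the quantity $\phi_\eps(P_i)$ is then nonconstant, and it has a zero or a pole exactly where $P_i$ fails to be regular for $\eps$. Choose $P_i(b)$ so that $\phi_\eps(P_i)=c^{-1}$. By Lemma \ref{lem:switch}(a), this cancels $c\otimes\lambda$. For $h\neq i$, take $P_h(a_k)=0$ and $P_h(b)\notin\{0,-P_h(\lambda)\}$. By Lemma \ref{lem:switch}(b), $T^\delta(P_h)$ does not change. The added element maps to zero under every $P_h$, so (i) is preserved, and in the end (ii) holds.

{\it Conditions (iii) and (iv).} Let $e_1',\dots,e_m'$ be a basis of the group obtained so far. Adjoin five more generators $b,a_1,\dots,a_4$, and add to $\delta$ the element
\[\Delta_{a_1}\Delta_{a_2}\Delta_{a_3}\Delta_{a_4}\Bigl((b)+\sum_j(b+e_j')\Bigr).\]
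As basis of the enlarged group we take $b$, the $b+a_k$, and the $b+e_j'$. This basis satisfies (iv). Put $P_i(a_k)=0$. Regularity and (iii) hold for all but finitely many choices of $P_i(b)$. Conditions (i) and (ii) are preserved, the latter by Lemma \ref{lem:switch}(b). \qed

\section{Relationships between coordinates}

Next we join the points $P_i$ by a path that is cut out by theta quotients. Let $a,b,c\in G$, and suppose that the $x$-coordinates $x_a,x_b,x_c$ of their images under $P$ are finite, with $x_c\neq x_a,x_b$. Then $P$ is regular for
\[\eps=\Delta_c\bigl((a)+(-a)-(b)-(-b)\bigr)\in I^3,\]
and (\ref{eq:shift}) gives
\begin{equation}\label{eq:ratio}
\phi_\eps(P)=\frac{x_c-x_a}{x_c-x_b}.
\end{equation}
We will adjoin to $G$ three {\it fixed} generators, which are always sent to the 2-torsion points $(0,0)$, $(1,0)$, and $(t,0)$. Then $0$, $1$, and $t$ are available as $x$-coordinates. Since
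\[X=\frac{0-X}{0-1},\qquad X-Y=X\cdot\frac{X-Y}{X-0},\]
any product of integer powers of nonzero $x$-coordinates and of their nonzero differences has the form $\phi_\eps$, with $P$ regular for $\eps$. We use such products to encode algebraic numbers, in the manner of von Staudt's constructions.

\begin{prop}\label{prop:path}
Let $G$, $\delta$, $P_i$ be as in Proposition \ref{prop:div}. Adjoin to $G$ the fixed generators and suitable free generators $e_{r+1},\dots,e_s$. Then there are a compact arc $\A\subset S(\C)$ through $t_1,\dots,t_n$, homomorphisms $Q_t:G\to E_t(\C)$ depending continuously on $t\in\A$, and $\eps_1,\dots,\eps_s\in I^3$, such that:
\begin{itemize}
\item[(i)] $Q_{t_i}$ extends $P_i$ and takes values in $E_{t_i}(\Qb)$;
\item[(ii)] $Q_t$ is regular for $\delta$, and each $T_j^\delta(Q_t)$ has a continuous logarithm on $\A$ that vanishes at every $t_i$;
\item[(iii)] $Q_t$ is regular for each $\eps_\nu$, and $\phi_{\eps_\nu}(Q_t)=1$;
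\item[(iv)] with $q_j=q(e_j)$, the $s\times s$ matrix $J=(\partial\log\phi_{\eps_\nu}/\partial q_j)$ is invertible at $Q_t$.
\end{itemize}
\end{prop}

\pf Take a smooth simple arc $\A$ through the $t_i$. Consider the set of $P\in\E^r(\C)$ that are regular for $\delta$ and satisfy $2P(e_j)\neq0$ for all $j$. Over $\A$ this set is a product of $\A$ and a connected fiber, as one sees by identifying $E_t(\C)$ with $(\mathbb{R}/\Z)^2$. So it has a continuous section $Q_t$ through the $P_i$.

By Proposition \ref{prop:div}(iv), a small loop around a general point of the hypersurface $P(e_j)=0$ changes $\log T_j^\delta$ by $\pm2\pi\sqrt{-1}$ and does not change the other logarithms. We insert such loops between consecutive $t_i$. Since $T_j^\delta(P_i)=1$, we can arrange (ii) in this way.

By Mergelyan's theorem, $x(Q_t(e_j))$ is uniformly approximated on $\A$ by polynomials $p_j\in\Qb[t]$. After adding a small interpolation polynomial, we have $p_j(t_i)=x(P_i(e_j))$ for all $i$. Let $\Sigma$ be the finite set of all Galois conjugates of $0,1,t_1,\dots,t_n$. We may assume that neither the leading coefficient nor any root of $p_j$ lies in $\Sigma$. Indeed, $p_j(t_i)\neq0$, so it suffices to add $\eta(t-c)^m\prod_i(t-t_i)$, where $c\notin\Sigma$ is rational, $m$ is large, and $\eta$ is a general small rational number.

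The function $x$ is a local coordinate away from the 2-torsion. If the approximation is close enough, we can therefore replace $Q_t$ by a nearby section through the $P_i$ with
\[x(Q_t(e_j))=p_j(t)=c_j\prod_k(t-\beta_{jk}),\qquad1\leq j\leq r.\]
It still satisfies (ii), and it extends holomorphically to a neighborhood of $\A$.

Let $\alpha_1,\dots,\alpha_d$ be the distinct conjugates of all the $c_j$ and $\beta_{jk}$, and put $H(X)=\prod_k(X-\alpha_k)\in\Q[X]$. Take an integer $m_0$ larger than $1$ and than all $|\alpha_k|$ and $|t_i|$. For $1\leq h\leq d$ we have $H(m_0+h)>0$, so $H(m_0+h)=u_h/v_h$ with integers $u_h,v_h\geq m_0$. Let $m_1$ be an integer larger than $m_0^2$, $m_0+d$, and all $u_h,v_h$. The set
\[W=\{\alpha_1,\dots,\alpha_d\}\cup\{m_0,m_0+1,\dots,m_1\}\]
contains none of $0,1,t_1,\dots,t_n$. We move $\A$ slightly, keeping the $t_i$ fixed, so that it avoids $W$.

For each $w\in W$ adjoin a free generator, and let $Q_t$ send it to a point with $x$-coordinate $w$, chosen continuously along $\A$. This point is never 2-torsion. Thus $s=r+|W|$, and the $x$-coordinates of the images of the $s$ generators are local coordinates on $E_t^s$ at $Q_t$. Call them $Y_j$ for $1\leq j\leq r$, and $X_w$ for $w\in W$. Consider the $s$ functions
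\begin{align}
&X_{m+1}-X_m\quad(m_0\leq m<m_1),\qquad X_{m_0}^2/X_{m_0^2},\label{eq:int}\\
&\frac{X_{v_h}}{X_{u_h}}\prod_{k=1}^d\left(X_{m_0+h}-X_{\alpha_k}\right)\quad(1\leq h\leq d),\label{eq:conj}\\
&\frac{X_{c_j}}{Y_j}\prod_k\left(t-X_{\beta_{jk}}\right)\quad(1\leq j\leq r).\label{eq:poly}
\end{align}
All of them equal $1$ at $Q_t$. By (\ref{eq:ratio}) they have the form $\phi_{\eps_\nu}$, and (iii) holds.

For (iv), take a tangent vector to $E_t^s$ at $Q_t$ on which their differentials vanish. By (\ref{eq:int}), the components $\dot X_m$ for $m_0\leq m\leq m_1$ have a common value $v$, and $(2m_0^{-1}-m_0^{-2})v=0$. So $v=0$. Then (\ref{eq:conj}) gives
\[\sum_{k=1}^d\frac{\dot X_{\alpha_k}}{m_0+h-\alpha_k}=0,\qquad1\leq h\leq d.\]
The matrix of this system is a Cauchy matrix, so $\dot X_{\alpha_k}=0$ for all $k$. Finally, (\ref{eq:poly}) gives $\dot Y_j=0$. \qed

\section{Conclusion of the proofs}

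\noindent{\it Proof of Theorem \ref{thm:main}.} Keep the notation of Proposition \ref{prop:path}. Adjoin free generators $\lambda_1,\dots,\lambda_s$ to $G$, write $z_\nu=q(\lambda_\nu)$, and for a positive integer $N$ put
\[\delta_N=\delta+N\sum_{\nu=1}^s\Delta_{\lambda_\nu}\eps_\nu\ \in\ I^4.\]
The functions $\log T_j^\delta$ are the partial derivatives of $\sum n_\ell\int^{q(\ell)}\log\sigma$, an elliptic analogue of the potential of Neumann and Zagier \cite{NZ}. In these terms, the $z_\nu$ serve as Lagrange multipliers for the constraints $\phi_{\eps_\nu}=1$.

Consider the following equations in $(q_j,z_\nu)$, for $t\in\A$, near the point given by $Q_t$ and $z=0$:
\begin{equation}\label{eq:system}
\begin{aligned}
\log F_{\eps_\nu}(z_\nu)&=0,&&1\leq\nu\leq s,\\
\sum_{\nu=1}^s\log\frac{F_{D_j\eps_\nu}(z_\nu)}{F_{D_j\eps_\nu}(0)}+\kappa\log T_j^\delta&=0,&&1\leq j\leq s.
\end{aligned}
\end{equation}
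For $\log T_j^\delta$ we use the branch in Proposition \ref{prop:path}(ii). The other logarithms are the branches that vanish at $(Q_t,0)$. By (\ref{eq:key}), when $\kappa=1/N$ the left sides, multiplied by $N$, are logarithms of the components of $T^{\delta_N}$ along the $\lambda_\nu$ and the $e_j$.

For $\kappa=0$, the point $(Q_t,0)$ is a solution. If $\eps_\nu=\sum n_\ell(\ell)$, then
\[\frac{\dd}{\dd z}\log F_{D_j\eps_\nu}(z)\Big|_{z=0}=\sum_\ell n_\ell\,\ell_j\,\frac{\sigma'}{\sigma}(q(\ell))=\frac{\partial\log\phi_{\eps_\nu}}{\partial q_j}.\]
So the Jacobian matrix of (\ref{eq:system}) with respect to $(q,z)$ at this solution is
\[\begin{pmatrix}J&*\\0&J^{\mathsf T}\end{pmatrix},\]
which is invertible. We apply the implicit function theorem along the compact arc $\A$. For $N$ large and $\kappa=1/N$, the system has a unique solution in a fixed small neighborhood of $(Q_t,0)$. This solution is continuous in $t$ and regular for $\delta_N$, and the Jacobian matrix there is invertible. At $t=t_i$ we have $\log T_j^\delta(Q_{t_i})=0$, so $(Q_{t_i},0)$ solves (\ref{eq:system}) for every $\kappa$. By uniqueness, it is the solution that we have found.

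Now consider the locus in $\E^{2s}$ of points that are regular for $\delta_N$, at which the $2s$ components of $T^{\delta_N}$ just mentioned equal $1$ and have independent differentials along the fiber. This locus is defined over $\Qb$ and is \'etale over $S$. Our solutions form a path in it, so they lie on one connected component $B$. This component contains the algebraic points $b_i=(Q_{t_i},0)$.

Let $K=\Qb(B)$, embedded in $\C$ over $\Qb$, and let $P:G\to E_t(K)$ be the generic point of $B$. Take an expression over $K$ with divisor $P_*\delta_N$, whose functions have $K$-rational zeros and poles. The fixed generators map to torsion points, and the other components of $T^{\delta_N}(P)$ equal $1$. By Lemma \ref{lem:tame}, adding a combination of symbols $\{c,h\}$ with $c\in K^*$ produces a class $\Xi$ that has no tame symbols on the generic fiber.

On a smooth surface the divisors of the tame symbols add up to zero. Hence the tame symbol of $\Xi$ along each closed fiber is constant. We cancel it over $b_i$ by a rational multiple of a symbol $\{c,u\}$, where $c\in\Qb^*$ and $u\in K^*$ is a uniformizer at $b_i$ and a unit at the other $b_h$. After removing from $B$ finitely many points different from the $b_i$, we have $\Xi\in K_2^T(\E\times_SB)$.

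To restrict $\Xi$ to the fiber over $b_i$, one divides each function by a suitable power of a uniformizer at $b_i$ and reduces it. This specializes the divisor of the function. Since $z=0$ at $b_i$, the restriction has an expression with divisor $P_{i*}\delta$. By Proposition \ref{prop:div}(i) and the remark after Theorem \ref{thm:GL}, it equals $M\xi_i$. The class $\Xi/M$ has the required properties. \qed

\noindent{\it Proof of Theorem \ref{thm:L}.} Apply Theorem \ref{thm:main} to the zero class at $t_0$ and to classes satisfying (\ref{eq:Be}) at $t_1,\dots,t_n$. The map $\{f,g\}\mapsto\frac{\dd f}f\wedge\frac{\dd g}g$ sends $\Xi$ to a logarithmic 2-form without residues. This form is therefore regular, and it equals $a\,\dd t\wedge\dd x/y$ for a regular function $a$ on $B$. We have
\[\dd\left(\log|f|\,\dd\arg g-\log|g|\,\dd\arg f\right)=\mathrm{Im}\left(\frac{\dd f}f\wedge\frac{\dd g}g\right).\]
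Let $\Xi_b$ be the restriction of $\Xi$ to the fiber over $b$. For a locally constant family of homology classes $\gamma$, Stokes' theorem gives
\[\dd\,r(\Xi_b,\gamma)=\frac1{2\pi}\,\mathrm{Im}\left(a\Bigl(\int_\gamma\frac{\dd x}y\Bigr)\dd t\right).\]
Choose a path in $B(\C)$ through $b_0,\dots,b_n$, and integrate from $b_0$ to $b_i$ with $\gamma=\gamma_i$. The regulator is $0$ at $b_0$ and $L'(C_i,0)$ at $b_i$. \qed

Our construction gives no useful bound for the degree or the genus of $B$. It would be interesting to know how small they can be for the classes in (\ref{eq:Be}), and for which classes $B$ can be taken to be a modular curve.

\end{document}
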